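# Inference for Low-rank Tensors at the Statistical Limit: Every Linear Functional by Complex Least Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study confidence intervals for functionals of a Tucker low-rank tensor in tensor regression, completion and PCA. We show that inference is possible for every linear functional, and indeed every polynomial functional, as soon as consistent estimation is. For bounded rank and side length $p$, regression requires only $n\gg p$ and $n\lambda^2/\sigma^2\gg p$, where the previous guarantee for general linear functionals required $n\gtrsim p^2$. Completion requires an additional factor $\log^3n$. In both models the design and noise distributions are unknown. No sparsity, incoherence or alignment condition is placed on the functional. For each functional the interval length is locally optimal up to a constant, and it attains the Cramér–Rao bound whenever the functional is asymptotically linear.

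The method reruns least squares with random complex weights. The real part of the fit is unbiased to all orders, and the imaginary part supplies the standard error.

## 1. Introduction

Low Tucker rank is a standard model for multiway data in neuroimaging, genomics and recommender systems. An analyst who fits it usually reports a number derived from the unknown tensor $\mathcal T\in\mathbb R^{p_1\times\cdots\times p_m}$: an entry, a contrast between groups of entries, or the predicted response to a new image. Each is a linear functional $\langle\mathcal Q,\mathcal T\rangle$. We ask when it admits a valid and short confidence interval, in three models.

In *tensor regression* we observe independent pairs with
$$Y_i=\langle\mathcal T,\mathcal X_i\rangle+\xi_i,\qquad i=1,\dots,n.\tag{1.1}$$
*Tensor completion* is (1.1) with $\mathcal X_i=\sqrt{p_*}\,e_{\omega_i}$, where $\omega_i$ is a random entry and $p_*=p_1\cdots p_m$. In *tensor PCA* we observe $\mathcal A=\mathcal T+\mathcal Z$.

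Let $\sigma$ be the noise level, $\lambda$ the smallest positive singular value of the matricizations of $\mathcal T$, and $p=\max_jp_j$. The effective sample size is
$$N=\frac{n\lambda^2}{\lambda^2+\sigma^2}\ \text{ in (1.1)},\qquad N=\frac{\lambda^2}{\sigma^2}\ \text{ in PCA}.$$
For bounded rank, and up to logarithms, consistent estimation is possible when $N\gg p$. The known polynomial-time methods need $N\gtrsim p^{m/2}$.

Xia, Zhang and Zhou [20] observed that the stronger, computational condition also permits inference without debiasing. They treated singular subspaces, and entries of rank-one tensors. Xu, Chen and Han [21] asked what is required for general linear functionals. For $m=3$ and rank $r$ they obtained $n\gtrsim p^2r$ in regression and $\lambda/\sigma\gtrsim p\sqrt r$ in PCA. These conditions exceed even the computational threshold. They also assume that $\mathcal Q$ is sufficiently aligned with $\mathcal T$, and that the design has i.i.d. entries.

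### 1.1. Summary of the Main Results

Let $d$ be the number of parameters, up to logarithms as specified in Section 3.1. Our only requirement on sample size and signal strength is
$$\varepsilon:=\sqrt{d/N}\to0 .$$

First, we fit least squares with random complex weights satisfying $\mathbb Ew=1$ and $\mathbb Ew^k=0$ for all $k\ge2$. For every polynomial $F$, the fit behaves like an oracle estimator up to a *relative* error $O(\varepsilon)$ (Theorem 1). Since the error is relative, no alignment condition is needed.

Second, a studentized statistic built from a few fits gives a valid interval for every $F$. If $F$ is asymptotically linear, the statistic has a Student limit and the interval is efficient under Gaussian noise (Theorem 2). The same fits give confidence regions of asymptotically exact level for the singular subspaces (Corollary 1).

Third, for every $\mathcal T$ and $F$, no honest interval is shorter by more than a constant factor on average near $\mathcal T$ (Theorem 3). For bounded rank the threshold $N\asymp p$ is sharp in regression and PCA. Across it, the optimal length for a single entry changes by a factor of order at least $p^{(m-1)/2}$ (Theorem 4).

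The procedure runs in polynomial time given any rough estimate of $\mathcal T$, which may come from the same data. Inference is therefore no harder than estimation, statistically or computationally.

### 1.2. Related Prior Work

Agterberg and Zhang [1] treated entries in Tucker PCA with heteroskedastic noise at the computational threshold. For low-rank $\mathcal Q$, [21] reaches $n\asymp pr^2$, using sample splitting with incoherence and alignment conditions. Entries and linear forms in completion were studied in [2, 5, 18] and by Ma and Xia [14]. The last paper reaches the statistical threshold, under conditions that depend on alignment and on $\|\mathcal Q\|_{\ell_1}/\|\mathcal Q\|_{\rm F}$, and thus favor sparse $\mathcal Q$.

General bias reduction for smooth functionals is developed in [4, 11, 12], and the jackknife for $Z$-estimators is analyzed in [13]. Bounds of that type are stated through smoothness norms of the functional. Here such a norm can exceed the standard error by a power of $p$, as it does for a single entry.

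Several of our ingredients have precedents. Imaginary Gaussian noise, which we use in PCA, was used for unbiased estimation and variance estimation by Stefanski [16] and Stefanski and Cook [17]. Real multipliers with prescribed moments appear in the wild bootstrap [15], and complex multipliers cancel unwanted terms in streaming algorithms [9]. Our analysis uses a jump analogue of conformal martingales [7]. Lemma 3 applies the counting method of [6] to the incoherent norm of [22], and (A.9) is of the type introduced in [10]. We are not aware of earlier use of the weights (3.1) for inference.

### 1.3. Organization

Section 2 fixes notation. Section 3 gives the procedure and its guarantees, Section 4 the lower bounds, and Section 5 a discussion. Proofs are in the Appendix.

## 2. Notation and Preliminaries

The order $m\ge2$ is fixed. On complex arrays, $\langle\cdot,\cdot\rangle$ and transposition are **bilinear, without conjugation**, while norms are the usual ones. We write $\|\cdot\|$ for Euclidean and operator norms, and $D^k$ for complex derivatives. Constants $c,C$ depend only on $m$ and the constants $K,L,M$ introduced below.

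Let $\mathcal T=\mathcal G\times_1U_1\cdots\times_mU_m$ have known Tucker rank $\mathbf r=(r_1,\dots,r_m)$, with orthonormal $U_j$ and complements $U_{j\perp}$. Put $r=\max_jr_j$. Let $G_j=\mathcal M_j(\mathcal G)$ be the $j$th matricization and $\Lambda_j=(G_jG_j^\top)^{1/2}\succeq\lambda I$. The *chart at $\mathcal T$* is
$$\phi(\theta)=(\mathcal G+\theta_0)\times_{j=1}^m\big(U_j+U_{j\perp}\theta_j\Lambda_j^{-1}\big).\tag{2.1}$$
Here $\theta_0\in\mathbb C^{r_1\times\cdots\times r_m}$ and $\theta_j\in\mathbb C^{(p_j-r_j)\times r_j}$. We regard $\theta$ as a vector in $\mathbb C^{d_0}$. Let $\mathcal K$ be the set of real tensors of rank at most $\mathbf r$ and Frobenius norm at most one.

**Lemma 1.**

(a) $D\phi(0)$ is an isometry. If $\|\theta\|\le\lambda$ and $b_1,\dots,b_k$ are unit vectors, then $D^k\phi(\theta)[b_1,\dots,b_k]=\sum_lc_l\mathcal S_l$ with $\mathcal S_l\in\mathcal K$ and $\sum_l|c_l|\le C\lambda^{1-k}$.

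(b) Every complex $\mathcal S$ of rank at most $\mathbf r$ with $\|\mathcal S-\mathcal T\|_{\rm F}\le\lambda/2$ equals $\phi(\theta)$ for a unique $\theta$. This $\theta$ is holomorphic in $\mathcal S$, and $\|\theta\|\le C\|\mathcal S-\mathcal T\|_{\rm F}$.

(c) $\mathcal K\subseteq2^{m+1}\operatorname{conv}\mathcal N$ for some $\mathcal N\subseteq\mathcal K$ with $\log|\mathcal N|\le C(\prod_jr_j+\sum_jp_jr_j)$.

For completion we also need row norms. For an entry $\omega=(\omega_1,\dots,\omega_m)$, set
$$|\theta|_{\omega,0}=\|\theta_0\|_{\rm F},\quad|\theta|_{\omega,j}=\sqrt p\,\|e_{\omega_j}^\top U_{j\perp}\theta_j\|,\quad|\theta|_\omega=\sum_{j=0}^m|\theta|_{\omega,j},\quad\|\theta\|_\infty=\max_\omega|\theta|_\omega .$$
Then $\|\theta\|\le C\|\theta\|_\infty\le C\sqrt p\,\|\theta\|$.

Let $\tau=\sigma/\sqrt n$, with $n=1$ in PCA. For a real polynomial $F$ of degree at most $L$ in the entries of the tensor, define
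$$f(\theta)=F(\phi(\theta))-F(\mathcal T),\qquad s_k=\frac{\tau^k\|D^kf(0)\|_{\rm F}}{\sqrt{k!}},\qquad s^2=\sum_{k\ge1}s_k^2 .\tag{2.2}$$
We assume $s>0$. It will turn out that $s$ is the order of the optimal standard error. We call $F$ *regular* along a sequence of problems if $s_1/s\to1$.

## 3. Inference for Functionals of a Tucker Low-rank Tensor

### 3.1. Estimating Procedure

We work under any one of Assumptions 1–3, in which $K$ is a constant.

**Assumption 1 (regression).** The pairs $(\mathcal X_i,\xi_i)$ are i.i.d., with $\mathbb E\xi\mathcal X=0$ and $\|\xi\|_{\psi_2}\le K\sigma$. For every real $\mathcal S$ with $\|\mathcal S\|_{\rm F}=1$,
$$\|\langle\mathcal X,\mathcal S\rangle\|_{\psi_2}\le K,\qquad\mathbb E\langle\mathcal X,\mathcal S\rangle^2\ge1/K,\qquad\mathbb E\xi^2\langle\mathcal X,\mathcal S\rangle^2\ge\sigma^2/K.$$

**Assumption 2 (completion).** The pairs $(\omega_i,\xi_i)$ are i.i.d., $n\ge3$, and each entry is sampled with probability in $[1/(Kp_*),K/p_*]$. Given $\omega$, the noise is centered, with $\psi_2$-norm at most $K\sigma$ and variance at least $\sigma^2/K$. Moreover $r\le K$, $p_j\ge p/K$ and $\|\mathcal T\|_{\rm F}\le K\lambda$. The tensor is incoherent: each row of each $U_j$ has norm at most $K/\sqrt p$.

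**Assumption 3 (PCA).** The entries of $\mathcal Z$ are i.i.d. $N(0,\sigma^2)$ with known $\sigma$.

The procedure uses neither $\sigma$ nor the design distribution under Assumptions 1 and 2. Under Assumptions 1 and 3 the ranks may grow and the condition number of $\mathcal T$ is unrestricted.

In regression and PCA, set
$$d=\prod_jr_j+\sum_jp_jr_j+\log n,\qquad\mathbb B=\{\|\theta\|<C_0\tau\sqrt d\}.$$
In completion, set $d=p\log^3n$ and $\mathbb B=\{\|\theta\|_\infty<C_0\tau\sqrt d\}$. Here $C_0$ is a large constant. With $\varepsilon=\sqrt{d/N}$ we have $\tau\sqrt d\le\varepsilon\lambda$, and in (1.1) also $d\le\varepsilon^2n$.

**Assumption 4 (initialization).** The real tensor $\tilde{\mathcal T}$ has rank $\mathbf r$, and $\|\tilde{\mathcal T}-\mathcal T\|_{\rm F}\le c_0\lambda$ for a small constant $c_0$. In completion it is also incoherent. It may depend on the data in any way.

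Our weights are
$$w=2e^{\mathrm i\varphi},\qquad\varphi\text{ having density }\frac{1+\cos\varphi}{2\pi}\text{ on }[-\pi,\pi].\tag{3.1}$$
They satisfy $\mathbb Ew=1$ and $\mathbb Ew^k=0$ for every $k\ge2$.

> **Algorithm 1: Complex Least Squares**
>
> **Input:** the data, $\tilde{\mathcal T}$, and a number of fits $M$.
>
> In (1.1), let $n_0=n-n^{2/3}$, draw $n'\sim\mathrm{Poisson}(n_0)$ once, and keep the first $\min(n',n)$ observations. Then repeat independently for $a=1,\dots,M$:
>
> 1. In (1.1), draw i.i.d. weights (3.1) and let $\mathcal L(\mathcal S)=\frac1{2n_0}\sum_iw_i(Y_i-\langle\mathcal X_i,\mathcal S\rangle)^2$. In PCA, draw a standard Gaussian tensor $\mathcal W$, put $\mathcal A'=\mathcal A+\mathrm i\sigma\mathcal W$, and let $\mathcal L(\mathcal S)=\frac12\langle\mathcal A'-\mathcal S,\mathcal A'-\mathcal S\rangle$.
> 2. Let $\tilde\phi$ be the chart at $\tilde{\mathcal T}$. From $\vartheta=0$, iterate $\vartheta\leftarrow\Pi\big(\vartheta-\eta\nabla(\mathcal L\circ\tilde\phi)(\vartheta)\big)$ with a small constant step $\eta$. In completion, $\Pi$ is the projection onto $\{\|\vartheta\|_\infty\le C\lambda(\tilde{\mathcal T})\}$. Otherwise it is the identity.
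>
> **Output:** the limits $\hat{\mathcal T}^{(a)}=\lim\tilde\phi(\vartheta)$.

**Remark 1 (initialization).** Assumption 4 is attainable whenever $\varepsilon\le c$. In regression and PCA, rank-constrained least squares has error $O(\tau\sqrt d)$, by the basic inequality and (A.2) with unit weights and rank $2\mathbf r$. In completion, use least squares over incoherent tensors of norm $O(\lambda)$. This class has a fine sup-norm net of size $e^{Cp\log n}$, so Hoeffding's inequality gives squared error $O(\varepsilon\lambda^2)$. For polynomial-time initializers under isotropic designs, see [8, 19, 23].

### 3.2. Inference for General Functionals

Let $\Sigma=\mathbb E\,\mathcal X\otimes\mathcal X$ and $H=D\phi(0)^\top\Sigma D\phi(0)$, with $\Sigma=I$ in PCA. The linearized estimator is
$$\gamma=\frac1{n_0}\sum_{i\le n'}w_i\xi_iH^{-1}D\phi(0)^\top\mathcal X_i\ \text{ in (1.1)},\qquad\gamma=D\phi(0)^\top(\mathcal Z+\mathrm i\sigma\mathcal W)\ \text{ in PCA}.$$

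**Theorem 1 (oracle representation).** Suppose one of Assumptions 1–3 holds and $\varepsilon\le c$. For one fit, there are an event $E$ with $\mathbb P(E)\ge1-Cd^{-2}$ and a random complex tensor $\hat{\mathcal T}$ with the following properties. On $E$, the iteration converges linearly to $\hat{\mathcal T}$ from every initializer satisfying Assumption 4. For every polynomial $F$ of degree at most $L$,
$$\big|\mathbb E[(F(\hat{\mathcal T})-F(\mathcal T))1_E]\big|\le Cs/d,$$
$$\big\|(F(\hat{\mathcal T})-F(\mathcal T)-f(\gamma))1_E\big\|_{L^4}\le C\varepsilon s,\qquad\|f(\gamma)1_E\|_{L^4}\le Cs.$$

Define the estimate and its standard error by
$$\hat F=\frac1M\sum_a\operatorname{Re}F(\hat{\mathcal T}^{(a)}),\qquad\hat s^2=\frac\kappa M\sum_a\big(\operatorname{Im}F(\hat{\mathcal T}^{(a)})\big)^2,\tag{3.2}$$
where $\kappa=(1+1/M)/2$ in (1.1) and $\kappa=1$ in PCA. Let
$$\Omega=n^{-1}H^{-1}D\phi(0)^\top\,\mathbb E[\xi^2\mathcal X\otimes\mathcal X]\,D\phi(0)H^{-1},$$
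with $\Omega=\sigma^2I$ in PCA, and put $\nu^2=\nabla f(0)^\top\Omega\nabla f(0)$. This is the sandwich variance of an oracle that knows the tangent space. For homoskedastic Gaussian noise it is the Cramér–Rao bound.

**Theorem 2 (confidence intervals).** Consider any sequence of problems satisfying one of Assumptions 1–3, with $\varepsilon\to0$, $d\to\infty$ and $M$ fixed. Suppose Assumption 4 holds with probability tending to one.

(a) For every $F$ we have $\hat s=O_{\mathbb P}(s)$. For each $\alpha\in(0,1)$ there is $x_\alpha$, depending only on $\alpha,m,L$, such that
$$\liminf\mathbb P\big(|\hat F-F(\mathcal T)|\le x_\alpha\hat s\big)\ge1-\alpha.$$

(b) If $F$ is regular, then $(\hat F-F(\mathcal T))/\hat s$ converges in law to Student's $t_M$. If in addition $M\to\infty$ sufficiently slowly, then
$$\frac{\hat F-F(\mathcal T)}{\nu}\xrightarrow{\rm d.}N(0,1),\qquad\frac{\hat s}{\nu}\xrightarrow{\rm p.}1 .$$

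The sequence is arbitrary, so (a) is uniform over tensors, functionals, designs and noise laws.

**Remark 2 (linear functionals).** Let $F=\langle\mathcal Q,\cdot\rangle$. Then $s_1=\tau\|P_{\mathbb T}\mathcal Q\|_{\rm F}$, where $P_{\mathbb T}$ projects onto the tangent space. For $J\subseteq[m]$ let $\mathcal Q_J=\mathcal Q\times_{j\in J}U_{j\perp}^\top\times_{j\notin J}U_j^\top$.

Consider a term of $f$ that involves exactly the factor blocks $\theta_j$, $j\in J$. Its coefficient norm is at most $\|\mathcal Q_J\|_{\rm F}\prod_{j\in J}\|\Lambda_j^{-1}\|_{\rm F}$ if it also contains $\theta_0$, and at most $\|\mathcal Q_J\|_{\rm F}\|\mathcal G\times_{j\in J}\Lambda_j^{-1}\|_{\rm F}$ otherwise. Hence
$$(s^2-s_1^2)^{1/2}\le C\tau\max_{J\ne\emptyset}\|\mathcal Q_J\|_{\rm F}\,(\sqrt r\,\tau/\lambda)^{\max(|J|-1,1)}.$$
Thus any $\mathcal Q$, however dense, is regular if $\|P_{\mathbb T}\mathcal Q\|_{\rm F}/\|\mathcal Q\|_{\rm F}\gg\sqrt r\,\tau/\lambda$. When $\varepsilon\to0$, so is any entry of an incoherent tensor of bounded rank with $\|P_{\mathbb T}\mathcal Q\|_{\rm F}\asymp p^{-(m-1)/2}$.

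For an arbitrary $\mathcal Q$ and Haar-distributed $U_j$, rotation invariance and Lemma 1(a) give
$$\mathbb Es_1^2=\tau^2d_0\|\mathcal Q\|_{\rm F}^2/p_*,\qquad\mathbb E(s^2-s_1^2)\le C\varepsilon^2\,\mathbb Es_1^2.\tag{3.3}$$

### 3.3. Inference for Principal Components

For orthonormal $V\in\mathbb R^{p_j\times r_j}$, let $F_V(\mathcal S)=\langle\mathcal S,\mathcal S\times_j(I-VV^\top)\rangle$. Define $\hat F_V$ and $\hat s_V$ by (3.2) with $\kappa=(1+7/M)/8$. Let $t_{M,\alpha}$ be the upper $\alpha$-quantile of $t_M$.

**Corollary 1 (subspaces in regression and completion).** In the setting of Theorem 2, suppose Assumption 1 or 2 holds and $r_j(p_j-r_j)\asymp d_0\to\infty$. Then $\mathrm{CR}_\alpha=\{V:\hat F_V\le t_{M,\alpha}\hat s_V\}$ satisfies
$$\mathbb P(U_j\in\mathrm{CR}_\alpha)\to1-\alpha,\qquad\sup_{V\in\mathrm{CR}_\alpha}\|\sin\Theta(V,U_j)\|_{\rm F}=O_{\mathbb P}(\tau\sqrt{d_0}/\lambda).$$

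For comparison, the regression result of [20] requires $N\gg p^{3/2}$ and an i.i.d. Gaussian design.

### 3.4. Proof Sketch

If $g$ is holomorphic near the disc $\{x+zy:|z|\le2\}$, then its power series and (3.1) give
$$\mathbb E\,g(x+wy)=g(x)+Dg(x)[y].\tag{3.4}$$
So, on average, adding one weighted observation has no effect beyond first order.

Start from the population loss, whose minimizer is $\mathcal T$. Let weighted observations arrive at Poisson times while the population loss is withdrawn at a constant rate. By (3.4) the two effects cancel, and *every polynomial of the fitted tensor is a martingale*. This gives unbiasedness.

We then show that the fit moves at speed $O(\tau)$ in each fixed direction, and differs from its linearization at speed $O(\varepsilon\tau)$. Induction on the degree of $F$ gives the relative error bound. In completion, the martingale also keeps the fit incoherent, which replaces leave-one-out arguments.

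## 4. Lower Bounds

Let $\pi$ be the real Gaussian law $N(0,\tau^2I_{d_0})$ conditioned on $\mathbb B$. Let $s(\theta)$ be defined as in (2.2), with derivatives taken at $\theta$. When the true tensor is $\phi(\theta)$, Theorems 1 and 2 hold with $s(\theta)$ in place of $s$; see the start of Section A.1. The next result is therefore a matching bound.

**Theorem 3 (optimal length for every functional).** Suppose one of Assumptions 1–3 holds, the noise is $N(0,\sigma^2)$ and independent of the design, $\varepsilon\le c$ and $\alpha<1/2$. Let $I$ be any interval that covers $F(\phi(\theta))$ with probability at least $1-\alpha$ for each real $\theta\in2\mathbb B$. Then
$$\int\mathbb E_\theta|I|\,d\pi(\theta)\ge c_\alpha\int s(\theta)\,d\pi(\theta).$$

**Theorem 4 (the threshold is sharp).** Let all $p_j=p$ and $\alpha<1/2$. Consider PCA, or regression with i.i.d. $N(0,1)$ design and independent Gaussian noise. Suppose $1\le N\le c_\alpha p$. If $I$ covers $\mathcal T_{1\cdots1}$ with probability at least $1-\alpha$ for all rank-one $\mathcal T$ of norm $\lambda$, then, for Haar-distributed factors,
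$$\mathbb E|I|\ge c_\alpha\lambda/\sqrt N\ge c_\alpha\tau.$$

When $\varepsilon\to0$, by contrast, (3.3) and Theorem 2 give length $O_{\mathbb P}(\tau p^{-(m-1)/2})$.

## 5. Discussion

In [20], inference without debiasing is explained by the gap between the statistical and computational thresholds. Our results show that, with complex weights, inference needs no such gap and extends to every polynomial functional.

Several limitations remain:

- The ranks are assumed known, and the threshold is shown to be sharp only for bounded rank.
- In completion we lose a factor $\log^3n$, and we assume bounded rank, condition number and incoherence.
- In PCA we assume Gaussian noise of known variance.
- The universal critical value $x_\alpha$ for nonregular functionals is conservative. We have not optimized it or studied the method numerically.

## Appendix A. Proofs

We use two supporting lemmas, proved in Section A.5.

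**Lemma 2.** Let $(R_t)_{t\le1}$ be a complex vector process with $\|R_0\|\le1$, such that every polynomial of $R_t$ is a local martingale. Suppose that, for all $u$, the continuous part of $\langle u,R_t\rangle$ accumulates quadratic variation at rate at most $C\|u\|^2$. Suppose also that the jump intensity $\varpi_t$ satisfies
$$\int|\langle u,z\rangle|^2(1+\|z\|)^{4k}\,\varpi_t(dz)\le C\|u\|^2 .$$
Then $\sup_t\|\langle A,R_t^{\otimes k}\rangle\|_{L^4}\le C_k\|A\|_{\rm F}$ for every $k$-tensor $A$.

**Lemma 3.** Under Assumption 2 with $n\ge p\log n$, the following holds with probability at least $1-n^{-2}$. For all $k\le2n$ and all real vectors $x_1,\dots,x_m$, two of which have norm at most one while the others have entries in $[-1,1]$,
$$\Big|\sum_{i\le k}w_i\xi_i\prod_jx_j(\omega_{ij})\Big|\le C\sigma\sqrt{n/p}\,\log^{3/2}n .$$

### A.1. Proof of Theorem 1

We rename $n_0$ as $n$ and let the sample size be $\mathrm{Poisson}(n)$. This changes $\tau$ by a factor $1+O(n^{-1/3})$ and probabilities by at most $e^{-cn^{1/3}}$.

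Of the chart we use only Lemma 1, the bound (A.3) below, and the fact that $D\phi(0)$ is real and close to an isometry. The proof therefore applies equally to $\phi(\theta^*+\cdot)$ when the truth is $\phi(\theta^*)$ with real $\theta^*\in\mathbb B$. The eigenvalues of $H$ and $\Omega/\tau^2$ lie in $[1/C,C]$.

A *state* is a pair $\Xi=(S,\mathcal E)$ of a complex symmetric operator and a complex tensor. Put $\Delta=\phi(\theta)-\mathcal T$, and let $\Psi(\theta)$ be the gradient of $\frac12\langle\Delta,S\Delta\rangle-\langle\mathcal E,\Delta\rangle$. Then
$$D\Psi(\theta)[b,b']=\langle D\phi\,b,S\,D\phi\,b'\rangle+\langle D^2\phi[b,b'],S\Delta-\mathcal E\rangle.\tag{A.1}$$
For a single observation write $e(\theta)=\xi-\langle\mathcal X,\Delta\rangle$ and $\ell=e^2/2$. Finally, let $|\mathcal E|_{\mathcal K}=\sup_{A\in\mathcal K}|\langle\mathcal E,A\rangle|$ and $|S|_{\mathcal K}=\sup_{A,A'\in\mathcal K}|\langle A,SA'\rangle|$.

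**Step 1: a path from the population loss to the sample loss.** In regression, call an observation *tame* if $|\xi|\le C\sigma\sqrt d$ and $\chi:=|\mathcal X|_{\mathcal K}\le C\sqrt d$. In completion, call it tame if $|\xi|\le\bar\sigma:=C\sigma\sqrt{\log n}$. By sub-Gaussianity and Lemma 1(c), tameness fails with probability at most $n^{-8}$.

Let $Z=(\mathcal X\otimes\mathcal X,\xi\mathcal X)1\{\text{tame}\}$, let $n_t$ be a Poisson process of rate $n$, and set
$$\Xi_t=\frac1n\sum_{i\le n_t}w_iZ_i+(1-t)\,\mathbb EZ,\qquad0\le t\le1 .$$
By Cauchy–Schwarz, $\Xi_0$ differs from $(\Sigma,0)$ by $O(n^{-4})$ in operator norm and $O(\sigma n^{-4})$ in Frobenius norm. In PCA, set $\Xi_t=(I,\sigma(\mathcal B_t+\mathrm i\mathcal B'_t))$ with independent tensor-valued Brownian motions. If all observations are tame, $\Xi_1$ represents the loss of Algorithm 1 up to an additive constant.

In regression and PCA, call $\Xi_t$ *good* if
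$$|S-\Sigma|_{\mathcal K}\le C\varepsilon,\qquad|\mathcal E|_{\mathcal K}\le C\tau\sqrt d.\tag{A.2}$$
In completion, call it good if the following hold:

1. Every index of every mode has been sampled at most $Cn/p$ times.
2. $\|D\phi(0)^\top(S-\Sigma)D\phi(0)\|\le C\varepsilon$.
3. $|\langle\mathcal E,x_1\otimes\cdots\otimes x_m\rangle|\le C\tau\sqrt d$ whenever all $\|x_j\|\le1$ and all but two of the $x_j$ have entries bounded by $p^{-1/2}$.

With probability at least $1-Cd^{-2}$, all observations are tame and all $\Xi_t$ are good. Indeed, with that probability $\sup_t|n_t-nt|\le C\sqrt{n\log n}$, so it suffices to take a union bound over the first $2n$ partial sums. For (A.2), apply Bernstein's inequality on the net of Lemma 1(c); in PCA use the reflection principle instead. Items 1 and 3 follow from Chernoff's inequality and Lemma 3. Item 2 follows from the matrix Bernstein inequality, since $\|D\phi(0)^\top\mathcal X\|^2\le Cp$.

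**Step 2: the Hessian.** Call a state *stable* if $\|D\Psi(\theta)-H\|<C_1\varepsilon$ on the closure of $2\mathbb B$. For a suitable $C_1$, every good state is stable, and it remains stable after adding $zZ/n$ with $|z|\le3$.

In regression and PCA this follows from (A.1), (A.2) and Lemma 1(a). One tame observation changes the two quantities in (A.2) by at most $Cd/n$ and $C\sigma d/n$. Differentiating (A.1) also gives $\|D^2\Psi\|\le C/\lambda$.

In completion, incoherence and (2.1) give, for $\|\theta\|_\infty\le C\lambda$,
$$|\langle\mathcal X,D^k\phi(\theta)[b_1,\dots,b_k]\rangle|\le C\lambda^{1-k}\sum_{j_1,\dots,j_k\text{ distinct}}\ \prod_l|b_l|_{\omega,j_l}.\tag{A.3}$$
The state is the integral of $(\mathcal X\otimes\mathcal X,\xi\mathcal X)$ against a complex measure $\mu$ on tame observations. By item 1,
$$\int|b|_\omega^2\,d|\mu|\le C\|b\|^2.\tag{A.4}$$
Hence the part of (A.1) that contains $S$ differs from its value at $\theta=0$ by at most $C\|\theta\|_\infty/\lambda\le C\varepsilon$. That value is controlled by item 2.

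For unit $b,b'$, the tensor $D^2\phi[b,b']$ is a combination of the rank-one tensors in item 3, with total coefficient at most $C/\lambda$. So the part containing $\mathcal E$ is also at most $C\varepsilon$.

Put $\varkappa=1+\bar\sigma/\lambda$. On $2\mathbb B$, (A.3) gives
$$|D\ell[b]|\le C\bar\sigma|b|_\omega,\quad|D^2\ell[b,b']|\le C\varkappa|b|_\omega|b'|_\omega,\quad|D^3\ell[b,b',b'']|\le\frac{C\varkappa}\lambda|b|_\omega|b'|_\omega|b''|_\omega.\tag{A.5}$$
Since $\varkappa^2p\log n/n\le C\varepsilon^2$, one more observation changes the Hessian by at most $C\varkappa p/n\le C\varepsilon$.

**Step 3: the martingale.** For a stable state, $x\mapsto x-H^{-1}\Psi(x)$ is $\frac12$-Lipschitz on the convex set $2\mathbb B$. So $\Psi$ has at most one zero $\hat\theta$ there. By the implicit function theorem, this zero depends holomorphically on the state. A zero exists within distance $C\|\Psi(\theta)\|$ of a point $\theta$ whenever that Euclidean ball lies in $2\mathbb B$.

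In particular, $\Xi_0$ has a zero of norm $O(\sigma n^{-4})$, which is exactly $0$ in PCA. Suppose next that a good state has its zero in the closure of $\mathbb B$, and add $zZ/n$ with $|z|\le3$. The new state has a zero in $2\mathbb B$, displaced by some $h$ with
$$\|h\|\le\frac{C|e|\chi}n\le C\varepsilon\tau\sqrt d\ \text{ (regression)},\qquad\|h\|\le\bar h:=\frac{C\bar\sigma\sqrt p}n\le\frac{C\varepsilon\tau}{\log n}\ \text{ (completion)}.\tag{A.6}$$
We can therefore follow the zero $\hat\theta_t$ up to and including the first time $\zeta$ at which the state is not good or $\hat\theta_t\notin\mathbb B$.

Let $\gamma_t=H^{-1}D\phi(0)^\top\mathcal E_t$, and let
$$R_t=\tau^{-1}\big(\gamma_t,\ (\hat\theta_t-\gamma_t)/\varepsilon\big),$$
stopped at $\zeta$. Then $\|R_0\|\le1$. Any polynomial of $R$ is a holomorphic function $g$ of the state. By (3.4), the generator applied to $g$ is
$$n\,\mathbb E\big[g(\Xi+wZ/n)-g(\Xi)\big]-Dg(\Xi)[\mathbb EZ]=0 .$$
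In PCA the generator vanishes because $g$ is harmonic. Thus every polynomial of $R_t$ is a martingale.

**Step 4: the increments.** We verify the remaining hypotheses of Lemma 2. In PCA,
$$d\hat\theta=D\Psi(\hat\theta)^{-1}D\phi(\hat\theta)^\top d\mathcal E .$$
This coefficient is within $C\varepsilon$ of $H^{-1}D\phi(0)^\top$, which suffices.

In (1.1), fix a good state with zero $\theta$ and add a fresh observation. The $L^q$ norms in this step refer to that observation only. Let $h$ and $h_0$ be the jumps of $\hat\theta$ and $\gamma$; both vanish if the observation is not tame. For a unit vector $u$, put $b=D\Psi(\theta)^{-1}u$. Pair the equation $\Psi(\theta+h)+\frac wn\nabla\ell(\theta+h)=0$ with $b$ to get
$$\langle u,h\rangle=\frac wn\,e(\theta)\langle\mathcal X,D\phi(\theta)b\rangle-\rho,\qquad|\rho|\le\frac2n\sup|D^2\ell[b,h]|+\sup|D^2\Psi[b,h,h]|.\tag{A.7}$$
The suprema are over the segment from $\theta$ to $\theta+h$.

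We have $\|D\phi(\theta)b-D\phi(0)H^{-1}u\|_{\rm F}\le C\varepsilon$. Also $e(\theta)-\xi=O(\varepsilon\sigma)$, in every $L^q$ in regression and surely in completion. So the first term in (A.7) equals $\langle u,h_0\rangle+O(\varepsilon\sigma/n)$, and $\langle u,h_0\rangle=O(\sigma/n)$. Both bounds hold in every $L^q$ in regression and in $L^2$ in completion. It remains to bound $\rho$.

*Regression.* Write $O_q$ for a bound in every $L^q$. By (A.6), $\|h\|=O_q(\sigma\sqrt d/n)$ and $\chi\|h\|=O_q(\sigma d/n)$. Note that $\sigma d/n\le\varepsilon\min(\sigma,\lambda)$. By Lemma 1(a), uniformly on the segment,
$$e=O_q(\sigma),\quad\langle\mathcal X,D\phi\,b\rangle=O_q(1),\quad\langle\mathcal X,D\phi\,h\rangle=O_q(\varepsilon\sigma),\quad\langle\mathcal X,D^2\phi[b,h]\rangle=O_q(\varepsilon).$$
Thus $D^2\ell[b,h]=O_q(\varepsilon\sigma)$. The other term of $\rho$ is at most $C\|h\|^2/\lambda=O_q(\varepsilon\sigma/n)$.

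The jump $z$ of $R$ therefore satisfies $\langle u,z\rangle=O_q(n^{-1/2})$ for every unit $u$. By Minkowski's inequality, $\|z\|=O_q(\sqrt{d/n})$. Hölder's inequality gives the hypothesis of Lemma 2.

*Completion.* Let $\beta=\sup_{\|u\|=1}\|\langle u,h\rangle\|_{L^2}$. By (A.5), the first term of $\rho$ has $L^2$ norm at most $C\varkappa\sqrt p\,\bar h/n\le C\varepsilon\sigma/n$.

For each fixed entry $\omega'$, we have $\mathbb E|h|_{\omega'}^2\le Cp\beta^2$. Cauchy–Schwarz and (A.4) then give
$$\mathbb E\Big(\int|b|_{\omega'}|h|_{\omega'}^2\,d|\mu|\Big)^2\le C\bar h^2\int|b|_{\omega'}^2\,\mathbb E|h|_{\omega'}^2\,d|\mu|\le Cp\bar h^2\beta^2 .$$
So the second term of $\rho$ has $L^2$ norm at most $C\varkappa\sqrt p\,\bar h\beta/\lambda\le C\varepsilon\beta$.

Now (A.7) yields $\beta\le C\sigma/n+C\varepsilon\beta$. Hence $\beta\le C\sigma/n$ and $\|\langle u,h-h_0\rangle\|_{L^2}\le C\varepsilon\sigma/n$. The jumps of $R$ are bounded by $C\bar h/(\varepsilon\tau)\le C$, so the hypothesis of Lemma 2 again holds.

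**Step 5: the path is rarely stopped.** In regression and PCA, a good state has $\|\hat\theta\|\le C\|\Psi(0)\|\le C\tau\sqrt d$. This lies well inside $\mathbb B$ when $C_0$ is large.

In completion, consider the $O(p)$ coordinates of the core block of $\hat\theta$ and of the matrices $U_{j\perp}\hat\theta_j$. Up to time $\zeta$, each is a martingale with predictable variation at most $C\tau^2$ and jumps at most $\bar h$. By Freedman's inequality, with probability at least $1-n^{-2}$ they all remain below $C\tau\sqrt{\log n}$. Then $\|\hat\theta_t\|_\infty\le C\tau\sqrt{p\log n}$, which is again well inside $\mathbb B$.

Let $E$ be the event that all observations are tame, the path is not stopped, and, in completion, (A.8) below holds. Put $\hat{\mathcal T}=\phi(\hat\theta_{1\wedge\zeta})$.

Write $R=(R',R'')$, so that $\gamma=\tau R'$ and $\hat\theta=\tau(R'+\varepsilon R'')$. As polynomials in $R$, the functions $f(\gamma)$ and $f(\hat\theta)-f(\gamma)$ have degree-$k$ coefficient tensors of Frobenius norm at most $Cs_k$ and $C\varepsilon s_k$ respectively. Lemma 2 gives both $L^4$ bounds.

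By the martingale property, $\mathbb Ef(\hat\theta_{1\wedge\zeta})$ equals its value at time $0$. That value is $O(sn^{-3})$, and zero in PCA. By Hölder's inequality, removing $E^c$ costs at most $Cs\,\mathbb P(E^c)^{3/4}$. This proves the bias bound.

**Step 6: convergence of the algorithm.** Work on $E$, in the chart $\tilde\phi$, and let $\tilde\Psi=\nabla(\mathcal L\circ\tilde\phi)$. By Lemma 1(b), $\hat{\mathcal T}=\tilde\phi(\hat\vartheta)$ with $\|\hat\vartheta\|\le C(c_0+\varepsilon)\lambda$ and $\tilde\Psi(\hat\vartheta)=0$.

At a stationary point, $D\tilde\Psi(\hat\vartheta)=J^\top D\Psi(\hat\theta)J$, where $D\tilde\phi(\hat\vartheta)=D\phi(\hat\theta)J$. Both chart derivatives are within $C(c_0+\varepsilon)$ of real isometries, and hence so is $J$. It follows that $\operatorname{Re}D\tilde\Psi(\hat\vartheta)[\bar\delta,\delta]\ge c\|\delta\|^2$ for all $\delta$.

We claim that, whenever $\hat\vartheta+\delta$ is feasible and $\|\delta\|\le\|\hat\vartheta\|$,
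$$\operatorname{Re}\langle\bar\delta,\tilde\Psi(\hat\vartheta+\delta)\rangle\ge c\|\delta\|^2,\qquad\|\tilde\Psi(\hat\vartheta+\delta)\|\le C\|\delta\| .$$
Provided $\hat\vartheta$ is feasible, each iteration then multiplies $\|\delta\|^2$ by at most $1-2c\eta+C\eta^2<1$.

In regression and PCA the claim follows from $\|D^2\tilde\Psi\|\le C/\lambda$. This holds as in Step 2, because (A.2) does not depend on the chart.

In completion, let $V_j$ be the factor of $\hat{\mathcal T}$ in (2.1). Its factor in the new chart is $V_j(\tilde U_j^\top V_j)^{-1}$, whose rows are $O(p^{-1/2})$. So $\hat\vartheta$ is feasible. The bounds (A.3), (A.4) and item 3 hold in the new chart, and they give $\|D\tilde\Psi\|\le C$ on the feasible set.

For modes $j\ne k$, let $A^{jk}$ count the samples at each pair of indices. By the matrix Bernstein inequality, with probability at least $1-Cn^{-2}$,
$$\|A^{jk}-\mathbb EA^{jk}\|\le C\sqrt{n\log n/p}.\tag{A.8}$$
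The entries of $\mathbb EA^{jk}$ are at most $Cn/p^2$. Therefore
$$\frac1n\sum_i|\delta|_{\omega_i,j}^2|\delta|_{\omega_i,k}^2\le C\|\delta\|^4+C\varepsilon\|\delta\|_\infty^2\|\delta\|^2.\tag{A.9}$$
If $j$ or $k$ is $0$, this follows directly from (A.4).

By (A.3), one observation contributes at most $C\lambda^{-1}|\delta|_\omega\sum_{j\ne k}|\delta|_{\omega,j}|\delta|_{\omega,k}$ to the third derivative of the noise-free loss in the directions $(\bar\delta,\delta,\delta)$. By Cauchy–Schwarz, (A.4) and (A.9), the average of these terms is at most $C(c_0+\sqrt\varepsilon)\|\delta\|^2$. By item 3, the noise part of the Hessian is at most $C\varepsilon$ throughout. The claim follows for small $c_0$ and $\varepsilon$. ∎

### A.2. Proof of Theorem 2

By Theorem 1, we may replace $F(\hat{\mathcal T}^{(a)})-F(\mathcal T)$ by $f(\gamma^{(a)})$, with error $o_{\mathbb P}(s)$. For independent standard Gaussian vectors $g_0,g_a,g'_a$, let
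$$\Gamma^{(a)}=\Omega^{1/2}(g_0+g_a+\mathrm i\sqrt2\,g'_a)\ \text{ in (1.1)},\qquad\Gamma^{(a)}=\Omega^{1/2}(g_0+\mathrm ig'_a)\ \text{ in PCA}.$$
We have $\mathbb E(\operatorname{Re}w)^2=\mathbb E(\operatorname{Im}w)^2=2$, $\mathbb E\operatorname{Re}w\operatorname{Im}w=0$ and $\mathbb Ew=1$. So $(\Gamma^{(a)})_a$ and $(\gamma^{(a)})_a$ have the same real covariance. In PCA they have the same law.

**Step 1: Gaussian approximation in (1.1).** The vector $(\gamma^{(a)})_a$ is the endpoint of a compound Poisson process of rate $n$. Its jumps are $h^{(a)}=n^{-1}w^{(a)}\xi H^{-1}D\phi(0)^\top\mathcal X$, without truncation. They satisfy $\mathbb E(h^{(a)})^{\otimes k}=0$ for all $k\ge1$. Under either assumption, for each fixed $l\ge0$,
$$n\,\mathbb E|\langle u,h\rangle|^2\|h\|^l\le C\tau^2(\varepsilon\tau)^l\|u\|^2.\tag{A.10}$$

Let $x_t$ be the endpoint obtained by running this process until time $t$, and a Brownian motion with the same covariance from time $t$ to time $1$. Lemma 2 applies to each replicate of this hybrid process, divided by $\tau$. Hence
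$$W=s^{-1}\sum_a\sum_{l\ge1}\tau^l\|D^lf(x_t^{(a)})\|_{\rm F}\quad\text{satisfies}\quad\|W\|_{L^4}\le C .$$

Write the increment of $(f(x^{(a)})/s)_a$ under a jump as $\Delta_1+\Delta_2$, where $\Delta_1$ is linear in $h$. Given $x_t$, each homogeneous part of the increment has mean zero. By (A.10),
$$n\,\mathbb E|\Delta_1|^2\le CW^2,\qquad n\,\mathbb E|\Delta_1|^3\le C\varepsilon W^3,\qquad n\,\mathbb E|\Delta_2|^2\le C\varepsilon^2W^2 .$$

Let $\psi:\mathbb C^M\to\mathbb R$ have three bounded real derivatives. The jump generator and the Brownian generator both have leading term $\frac n2\mathbb E\,D^2\psi[\Delta_1,\Delta_1]$. Therefore
$$\Big|\frac d{dt}\mathbb E\,\psi\big((f(x_t^{(a)})/s)_a\big)\Big|\le C_\psi\,n\,\mathbb E\big(|\Delta_1|^3+|\Delta_1||\Delta_2|+|\Delta_2|^2\big)\le C_\psi\varepsilon .$$
The vectors $(f(\gamma^{(a)})/s)_a$ and $(f(\Gamma^{(a)})/s)_a$ are tight, so they have the same subsequential limits in law. It remains to study the Gaussian vector.

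**Step 2: arbitrary functionals.** The law of $\Gamma^{(a)}$ is invariant under multiplication by $e^{\mathrm it}$. So $\mathbb Ef(\Gamma^{(a)})^2=0$, and the real and imaginary parts of $f(\Gamma^{(a)})$ have the same second moment $\upsilon^2$. By Wick's formula, $\upsilon\asymp s$. This gives $\hat s=O_{\mathbb P}(s)$.

The Carbery–Wright inequality [3] states that a real polynomial $P$ of degree at most $k$ in a Gaussian vector satisfies $\mathbb P(|P|\le\delta\|P\|_{L^2})\le Ck\delta^{1/k}$, with an absolute constant $C$. Take $k=(m+1)L$.

If the mean square of the $M$ imaginary parts is at most $\delta^2\upsilon^2$, then at least half of them are at most $\sqrt2\,\delta\upsilon$ in modulus. By Markov's inequality, this has probability at most $Ck\delta^{1/k}$. The average of the real parts exceeds $y\upsilon$ in modulus with probability at most $y^{-2}$.

Choose $\delta$ and $y$, depending only on $\alpha$ and $k$, so that these two bounds sum to at most $\alpha$. Since $\kappa\ge1/2$, part (a) holds with $x_\alpha=2y/\delta$.

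**Step 3: regular functionals.** Here $\nu\asymp s$ and $f(\Gamma^{(a)})=\langle\nabla f(0),\Gamma^{(a)}\rangle+o_{\mathbb P}(\nu)$. After division by $\nu$, the limit is $G_0+G_a+\mathrm i\sqrt2\,G'_a$ in (1.1) and $G_0+\mathrm iG'_a$ in PCA, with independent standard normal variables. The studentized ratio of these limits has law $t_M$. A diagonal argument gives the statement for slowly growing $M$. ∎

### A.3. Proof of Corollary 1

For $V=U_j$ we have $F_V(\mathcal T)=0$ and $f(\theta)=\langle\theta_j,\theta_j\rangle+f_+(\theta)$. Expanding (2.1) as in Lemma 1(a) gives
$$\|\nabla f_+(\theta)\|\le C\lambda^{-1}\|\theta\|^2(1+\|\theta\|/\lambda)^{2m}.$$
Since $\mathbb Ef_+(\Gamma^{(a)})=0$, the Gaussian Poincaré inequality yields
$$\|f_+(\Gamma^{(a)})\|_{L^2}\le C\tau^3d_0/\lambda\le C\varepsilon\tau^2\sqrt{d_0}.$$
Hence $s\asymp\tau^2\sqrt{d_0}$, and $f_+$ is negligible.

Diagonalize the $j$th block of $\Omega$. The quadratic term becomes $\sum_l\varsigma_l(g_{0l}+g_{al}+\mathrm i\sqrt2\,g'_{al})^2$, with all $\varsigma_l\asymp\tau^2$. The real parts of these squares have variance $16$, and covariance $2$ across different $a$. The imaginary parts have variance $16$ and are uncorrelated with each other and with the real parts. The average of the real parts therefore has variance $2+14/M=16\kappa$. Lyapunov's theorem and Step 1 of Section A.2 give $\hat F_{U_j}/\hat s_{U_j}\to t_M$ in law.

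For the diameter, let $\delta=\max_a\|\hat{\mathcal T}^{(a)}-\mathcal T\|_{\rm F}$. By Lemma 2 with $k=1$, $\delta=O_{\mathbb P}(\tau\sqrt{d_0})$. Put $x^2=F_V(\mathcal T)$. Then $|F_V(\hat{\mathcal T}^{(a)})-x^2|\le2x\delta+\delta^2$, so $V\in\mathrm{CR}_\alpha$ forces $x\le C_\alpha\delta$. Finally, $x\ge\lambda\|\sin\Theta(V,U_j)\|_{\rm F}$. ∎

### A.4. Proofs of Theorems 3 and 4

*Proof of Theorem 3.* We have $\mathrm{KL}(\mathbb P_\theta,\mathbb P_{\theta'})\le C\|\theta-\theta'\|^2/\tau^2$. Choose $\delta=\delta(\alpha)$ so that $\|\theta-\theta'\|\le\delta\tau$ implies total variation distance at most $(1-2\alpha)/2$. Under $\mathbb P_\theta$, the interval $I$ then contains both target values with probability at least $(1-2\alpha)/2$.

Restrict $f$ to the line through $\theta$ in the direction of $\nabla f(\theta)$. Markov's inequality for the derivative of a polynomial provides such a $\theta'$ with $|f(\theta')-f(\theta)|\ge c\delta\tau\|\nabla f(\theta)\|$. Thus $\mathbb E_\theta|I|\ge c_\alpha\tau\|\nabla f(\theta)\|$ on $\mathbb B$.

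Now let $\theta\sim N(0,\tau^2I)$. Since $f$ has bounded degree, its Hermite expansion gives $\mathbb Es(\theta)^2\le C\tau^2\mathbb E\|\nabla f(\theta)\|^2$. By hypercontractivity and the Paley–Zygmund inequality, $\|\nabla f\|^2\ge\frac12\mathbb E\|\nabla f\|^2$ with probability at least $c$. For large $C_0$, conditioning on $\mathbb B$ removes probability at most $c/2$. Therefore $\int s(\theta)\,d\pi\le C\tau\int\|\nabla f\|\,d\pi$. ∎

*Proof of Theorem 4.* Write $\mathcal T=\lambda u_1\otimes\cdots\otimes u_m$. Let $a^m=\delta/\sqrt N$ for a small constant $\delta\le2^{-m}$. Under the alternative prior, $u_j=ae_1+\sqrt{1-a^2}\,v_j$ with independent uniform unit vectors $v_j\perp e_1$. Then $\mathcal T_{1\cdots1}=\delta\lambda/\sqrt N$.

As reference measure, take pure noise in PCA. In regression, take $Y\sim N(0,\lambda^2+\sigma^2)$ independent of $\mathcal X$. For two draws from the prior, put $x=\prod_j\langle u_j,u'_j\rangle$. The inner product of their likelihood ratios is $e^{Nx}$ in PCA. In regression it is $(1-Nx/n)^{-n}$, by Mehler's formula. Both are at most $(1-|x|)^{-N}$.

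Let $\rho_j=\langle v_j,v'_j\rangle$ and $y_j=a^2+(1-a^2)|\rho_j|$, so that $|x|\le\max_jy_j^m$. We have
$$-\log(1-y_j^m)\le C\big(a^{2m}-\log(1-\rho_j^2)\big).$$
For $|\rho_j|\le1/4$, this follows from $y_j\le1/2$ and $y_j^m\le2^m(a^{2m}+\rho_j^2)$. Otherwise it follows from $1-y_j^m\ge\frac38(1-\rho_j^2)$.

Since $\rho_j^2\sim\mathrm{Beta}(\frac12,\frac{p-2}2)$, we have $\mathbb E(1-\rho_j^2)^{-(p-2)/4}\le C$. By Jensen's inequality, the $\chi^2$-divergence of the mixture from the reference is at most $\exp(C\delta^2+CN/p)-1$. The same argument with $a=0$ applies to the Haar prior. So the two mixtures are within total variation distance $C(\delta+\sqrt{N/p})$.

Under the Haar prior, $\mathbb E\mathcal T_{1\cdots1}^2=\lambda^2p^{-m}$. Hence $|\mathcal T_{1\cdots1}|\le\delta\lambda/(2\sqrt N)$ except with probability $4N/(\delta^2p^m)$. Choose first $\delta$ and then $c_\alpha$ small. With probability at least $(1-2\alpha)/2$ under the Haar mixture, $I$ contains both $\delta\lambda/\sqrt N$ and a point of modulus at most half of that. ∎

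### A.5. Proofs of supporting lemmas

*Proof of Lemma 1.* (a) Expand (2.1) into terms that are multilinear in the blocks of $\theta$. The $m+1$ linear terms are mutually orthogonal, and $\Lambda_j^{-1}G_j$ has orthonormal rows. So $D\phi(0)$ is an isometry.

A term containing $k$ blocks has norm at most $\lambda^{1-k}$ times the product of their norms. Indeed, one block is either $\theta_0$ or can be combined with $\Lambda_j^{-1}G_j$, and each other block costs a factor $1/\lambda$. For real blocks, the term has rank at most $\mathbf r$. Split complex blocks into real and imaginary parts and differentiate.

(b) Let $\delta=\|\mathcal S-\mathcal T\|_{\rm F}$ and $\mathcal G'=\mathcal S\times_{j=1}^mU_j^\top=\mathcal G+\theta_0$. Then $\|\theta_0\|_{\rm F}\le\delta$, so $G'_j=\mathcal M_j(\mathcal G')$ has rank $r_j$. The column space of $\mathcal M_j(\mathcal S)$ is therefore that of $U_j+U_{j\perp}B_j$ for a unique $B_j$. Thus $\mathcal S=\phi(\theta)$ with $\theta_j=B_j\Lambda_j$. Moreover,
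$$B_jG'_j=U_{j\perp}^\top\mathcal M_j(\mathcal S\times_{k\ne j}U_k^\top),$$
and the right side has norm at most $\delta$. Hence $\|\theta_j\|_{\rm F}=\|B_jG_j\|_{\rm F}\le\delta+\|\theta_j\|_{\rm F}\,\delta/\lambda$, which gives $\|\theta_j\|_{\rm F}\le2\delta$. Multiplying the display by $G_j^\top(G'_jG_j^\top)^{-1}$ shows that $B_j$ is holomorphic in $\mathcal S$.

(c) A unit ball of dimension $q$ has a $\frac12$-net of size at most $5^q$, and it lies in twice the convex hull of that net. Apply this to the core in Frobenius norm and to each factor in operator norm, and use multilinearity. ∎

*Proof of Lemma 2.* We may take $A$ symmetric. Let $X_t=\langle A,R_t^{\otimes k}\rangle$, $A_l=A[R_{t-}^{\otimes(k-l)}]$ and $W_t=\sum_{l=1}^k\|A_l\|_{\rm F}$. A jump $z$ changes $X$ by $\sum_{l\ge1}\binom kl\langle A_l,z^{\otimes l}\rangle$, and
$$|\langle A_l,z^{\otimes l}\rangle|\le\|A_l[z]\|_{\rm F}\|z\|^{l-1}.$$
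Here $\|A_l[z]\|_{\rm F}^2$ is a sum of squared linear forms in $z$, whose squared norms add up to $\|A_l\|_{\rm F}^2$. So the predictable variation of $X$ grows at rate at most $CW_t^2$. Likewise, the compensator of $\sum|\Delta X|^4$ grows at rate at most $CW_t^4$. The Burkholder–Rosenthal inequality gives
$$\mathbb E|X_t|^4\le C\|A\|_{\rm F}^4+C\int_0^1\mathbb EW_{t'}^4\,dt' .$$
The entries of each $A_l$ are forms of degree less than $k$ in $R$. By induction on $k$ and Minkowski's inequality, $\|W_t\|_{L^4}\le C\|A\|_{\rm F}$. ∎

*Proof of Lemma 3.* Suppose that $x_1,x_2$ are the two vectors of norm at most one. By multilinearity we may take the others to be sign vectors.

Sorting the coordinates of a vector in the unit ball expresses it as a combination of normalized signed indicator vectors, with total coefficient at most $C\sqrt{\log p}$. At the price of a factor $C\log n$, we may thus take $x_1,x_2$ to be normalized signed indicators of sets of sizes $q_1\le q_2$.

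Let $Q$ be the number of the first $2n$ samples whose first two indices lie in these sets. There are at most $e^{Cq_2\log n}$ pairs of signed sets of these sizes. By Chernoff's inequality, simultaneously for all pairs,
$$Q\le Cnq_1/p,\qquad Q\le C(nq_1q_2/p^2+q_2\log n).$$
The remaining vectors induce at most $2^{\min(Q,mp)}$ sign patterns on these samples.

Condition on the $\omega_i$. Apply Hoeffding's inequality with a union bound over the sizes, the signed sets, the sign patterns and $k$. The square of the sum is then at most
$$\frac{C\sigma^2\,Q\,\big(q_2\log n+\min(Q,p)\big)}{q_1q_2}.$$
The first bound on $Q$ gives $Qq_2\log n\le Cnq_1q_2\log n/p$. The two bounds together give
$$Q\min(Q,p)\le Cnq_1q_2/p+CQq_2\log n\le Cnq_1q_2\log n/p .$$
So the sum is at most $C\sigma\sqrt{n\log n/p}$. Restoring the factor $\log n$ completes the proof. ∎

## References

1. Agterberg, J. and Zhang, A. R. (2024). Statistical inference for low-rank tensors: heteroskedasticity, subgaussianity, and applications. arXiv:2410.06381.
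2. Cai, C., Poor, H. V. and Chen, Y. (2020). Uncertainty quantification for nonconvex tensor completion. *ICML*.
3. Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* 8.
4. Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
5. Chen, Y., Fan, J., Ma, C. and Yan, Y. (2019). Inference and uncertainty quantification for noisy matrix completion. *PNAS* 116.
6. Friedman, J., Kahn, J. and Szemerédi, E. (1989). On the second eigenvalue of random regular graphs. *STOC*.
7. Getoor, R. K. and Sharpe, M. J. (1972). Conformal martingales. *Invent. Math.* 16.
8. Han, R., Willett, R. and Zhang, A. R. (2022). An optimal statistical and computational framework for generalized tensor estimation. *Ann. Statist.* 50.
9. Kane, D., Mehlhorn, K., Sauerwald, T. and Sun, H. (2012). Counting arbitrary subgraphs in data streams. *ICALP*.
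10. Keshavan, R., Montanari, A. and Oh, S. (2010). Matrix completion from a few entries. *IEEE Trans. Inform. Theory* 56.
11. Koltchinskii, V. and Li, M. (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.
12. Koltchinskii, V. and Zhilova, M. (2018). Efficient estimation of smooth functionals in Gaussian shift models. arXiv:1810.02767.
13. Lin, L., Su, F., Mou, W., Ding, P. and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.
14. Ma, W. and Xia, D. (2024). Statistical inference in tensor completion: optimal uncertainty quantification and statistical-to-computational gaps. arXiv:2410.11225.
15. Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. *Ann. Statist.* 21.
16. Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. *Comm. Statist. Theory Methods* 18.
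17. Stefanski, L. A. and Cook, J. R. (1995). Simulation-extrapolation: the measurement error jackknife. *J. Amer. Statist. Assoc.* 90.
18. Xia, D. and Yuan, M. (2021). Statistical inferences of linear forms for noisy matrix completion. *J. R. Stat. Soc. B* 83.
19. Xia, D., Yuan, M. and Zhang, C.-H. (2021). Statistically optimal and computationally efficient low rank tensor completion from noisy entries. *Ann. Statist.* 49.
20. Xia, D., Zhang, A. R. and Zhou, Y. (2022). Inference for low-rank tensors – no need to debias. *Ann. Statist.* 50. arXiv:2012.14844.
21. Xu, K., Chen, E. and Han, Y. (2025). Statistical inference for low-rank tensor models. arXiv:2501.16223.
22. Yuan, M. and Zhang, C.-H. (2017). Incoherent tensor norms and their applications in higher order tensor completion. *IEEE Trans. Inform. Theory* 63.
23. Zhang, A. and Xia, D. (2018). Tensor SVD: statistical and computational limits. *IEEE Trans. Inform. Theory* 64.
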